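# Cyclic $A_\infty$-algebras in characteristic $p$: Frobenius, supersingularity and tensor products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a proper Calabi–Yau $A_\infty$-algebra over a perfect field of characteristic $p$ has a cyclic model. The complete obstruction is expressed through the cyclotomic Frobenius of topological Hochschild homology. The derived category of an elliptic curve or a K3 surface has a cyclic model if and only if the variety is supersingular. That of a Calabi–Yau threefold has one if and only if the threefold has infinite Artin–Mazur height. In every positive characteristic we construct a cyclic $A_\infty$-algebra whose tensor square is not quasi-isomorphic to any cyclic $A_\infty$-algebra. This disproves a conjecture of Tradler and Umble in positive characteristic.

## 1. Introduction

Tradler and Umble [TU], working over an arbitrary commutative ring, showed that the standard tensor product of two cyclic $A_\infty$-algebras is not strictly cyclic. They conjectured [TU, Remark 6.3] that tensor products nevertheless preserve Cho's strong homotopy inner products [C], that is, the property of being quasi-isomorphic to a cyclic algebra. Behind this lies a more basic question: *which $A_\infty$-algebras have a cyclic model?*

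### Previous results

In characteristic zero the answer is known. Kontsevich and Soibelman [KS, §10] proved that every proper Calabi–Yau structure comes from a cyclic minimal model. Amorim and Tu [AT] constructed a cyclic tensor product. The existence theorems for Fukaya categories [F, G] and for genus one curves and orders over curves [P] also assume characteristic zero.

In characteristic $p$ it is known that group cohomology obstructs the strictification argument; see the introduction of [G]. To my knowledge the obstruction has not been computed, and the question has not been decided for derived categories of Calabi–Yau varieties or for tensor products. A related recent result is that the mod $p$ cochain algebra of a surface of genus at least two is not formal [X].

### Conventions

Throughout, $k$ is a perfect field of characteristic $p>0$ and gradings are homological. All $A_\infty$-algebras are homologically unital; strict units are not required. *Proper* means that the total homology is finite-dimensional.

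A *cyclic* $A_\infty$-algebra of dimension $d$ has a graded symmetric pairing $A_i\otimes A_{-d-i}\to k$, nondegenerate on homology, such that every $\langle m_n(a_1,\dots,a_n),a_{n+1}\rangle$ is invariant under rotation, with the usual signs. For $p=2$ we also require $\langle a,a\rangle=0$, as is usual for symplectic forms. This is automatic for odd $d$. A *cyclic model* of $A$ is a cyclic algebra quasi-isomorphic to $A$. It need not be minimal or finite-dimensional.

A *Calabi–Yau structure* of dimension $d$ on a proper algebra $A$ is a linear map $\tau\colon HC_{-d}(A)\to k$ such that $(a,b)\mapsto\tau(ab)$ is nondegenerate on $H_*(A)$. A cyclic model induces one, as recalled in §2.

### Results

The cyclotomic Frobenius gives a semilinear map $\varphi\colon THH_j(A)\to HP_j(A)$. For $m\equiv j \pmod 2$ consider
$$\varphi_m\colon THH_j(A)\xrightarrow{\varphi}HP_j(A)\cong HP_m(A)\to HC_m(A),$$
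and let $\rho\colon THH_j(A)\to HH_j(A)\to HC_j(A)$ be the natural map. For a family of subspaces $L=(L_m\subset HC_m(A))_{m\in\mathbb Z}$ put
$$\Gamma_m^r(L)=\begin{cases}\varphi_m\big(THH_{r-1}(A)\big)& r\not\equiv m \pmod 2,\\ \varphi_m\big(\rho^{-1}L_r\big)& r\equiv m \pmod 2.\end{cases}$$
Define an increasing sequence of families and its union by
$$L^{(0)}=0,\qquad L_m^{(n+1)}=\Gamma_m^{\lfloor m/p\rfloor}(L^{(n)}),\qquad L=\bigcup_n L^{(n)} .$$

**Theorem A.** *Let $A$ be a proper $A_\infty$-algebra over $k$.*

1. *$L_m$ is the kernel of the map from $HC_m(A)$ to the homology $H^\lambda_m(A)$ of Connes' complex of cyclic coinvariants.*
2. *A Calabi–Yau structure $\tau$ of dimension $d$ is induced by a cyclic model if and only if it vanishes on*
$$K_d(A):=\Gamma_{-d}^{\lfloor (2-d)/p\rfloor}(L)\subset HC_{-d}(A).$$
*In that case the cyclic model can be chosen minimal.*

Let $X$ be a smooth, projective, geometrically connected variety of dimension $d\ge1$ with trivial canonical bundle. Call $X$ *cyclic* if $R\mathrm{End}(G)$ has a cyclic model for a generator $G$ of $\mathrm{Perf}(X)$. We show that the same then holds for every perfect complex $G$.

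Say that $X$ has *infinite height* if each $H^d(X,W_n\mathcal O)$ has length $n$ and is killed by Frobenius. Equivalently, $H^d(X,W\mathcal O)$ is the Cartier module of $\widehat{\mathbb G}_a$. For K3 surfaces and strict Calabi–Yau varieties this is the usual condition on the Artin–Mazur formal group [AM]. K3 surfaces of infinite height are called supersingular.

**Theorem B.**

1. *An elliptic curve is cyclic if and only if it is supersingular.*
2. *If $d=2$ or $3$, then $X$ is cyclic if and only if it has infinite height.*
3. *If $d\ge4$ and $X$ is cyclic, then it has infinite height.*

For example, for $p\ne5$ the Fermat quintic threefold is cyclic exactly when $p\not\equiv1\pmod 5$, by the height computation in [GK]. So the Kontsevich–Soibelman theorem fails for this one variety at infinitely many primes. For $d\geq 4$ Theorem A remains a complete criterion, but I extract only the necessary condition from it.

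**Theorem C.** *Over every algebraically closed field of positive characteristic there is a smooth, finite-dimensional, minimal cyclic $A_\infty$-algebra $A$ of dimension $3$ such that $A\otimes A$ has no cyclic model.*

The quasi-isomorphism type of $A\otimes A$ does not depend on the diagonal of the associahedra used to define it [LOT]. Thus no choice of diagonal, pairing or model repairs the failure.

**Theorem D.** *For a closed orientable surface $\Sigma$ of genus $g\ge2$, the cochain algebra $C^*(\Sigma;k)$ has no cyclic model.*

Since $H^*(\Sigma;k)$ is cyclic, this strengthens the non-formality statement of [X]. It also shows that a Fukaya category over $k$ has no cyclic model if some object has endomorphism algebra $C^*(\Sigma;k)$. An example is the zero section of $T^*\Sigma$.

## 2. Reduction to a linear problem

Replace $A$ by a minimal model, and put $\mathbf B=\bigoplus_{n\ge1}(sA)^{\otimes n}$. A homogeneous tensor has an *arity* $n$ and a *bar degree* $q$, which is its degree in $\mathbf B$.

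Let $b'$ and $b$ be the bar and Hochschild differentials. Let $t$ move the last factor to the front with the Koszul sign, and let $N=1+t+\dots+t^{n-1}$ in arity $n$. Then
$$b(1-t)=(1-t)b',\qquad b'N=Nb .$$
Both differentials lower $q$ by one and strictly lower $n$. The invariants $\mathbf B^{\rm inv}=\ker(1-t)$ form a subcomplex for $b'$. The complex $(\mathbf B,b')$ is acyclic because $A$ is homologically unital.

Let $P$ be the direct sum totalization of the periodic cyclic bicomplex. It has a copy of $\mathbf B$ in each column $i\in\mathbb Z$. Even columns carry $b$ and odd columns carry $-b'$. The map from column $i$ to column $i-1$ is $N$ for even $i$ and $1-t$ for odd $i$. A tensor of bar degree $q$ in column $i$ has total degree $q-1+i$.

Columns $0$ and $1$ form a mixed complex $\mathbf H$ computing $HH(A)$, with Connes operator $N$. We have $P=\mathbf H[u^{\pm1}]$, where $|u|=-2$. The quotient $CC$ of $P$ by its negative columns computes $HC(A)$.

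Write $F_{n,q}$ for the span of tensors of arity at most $n$ and bar degree at most $q$, in any of these complexes. Put
$$J_{m,q}(n)=\operatorname{im}\big(H_m(F_{n,q}P)\to HC_m(A)\big),\qquad J_{m,q}=\bigcup_nJ_{m,q}(n).$$
For a cycle $x=(x_i)_{i\ge0}$ of $CC$, the rule $x\mapsto Nx_0$ defines a map
$$\nu\colon HC_m(A)\to H_{m+1}(\mathbf B^{\rm inv},b').$$

**Lemma 2.1.** *The kernel of $HC_m(A)\to H^\lambda_m(A)$ is $J_{m,m}$. The kernel of $\nu$ is $J_{m,m+2}$.*

*Proof.* A class dies in $H^\lambda_m$ exactly when $x_0\in\operatorname{im}b+\operatorname{im}(1-t)$, that is, when it has a representative with $x_0=0$. These representatives are the cycles of $P$ supported in columns $\ge1$. In total degree $m$ this means bar degree $\le m$.

A class dies under $\nu$ exactly when there is $x_{-1}$ with $(1-t)x_{-1}=0$ and $b'x_{-1}=Nx_0$. This says that $x$ extends to a cycle of $P$ supported in columns $\ge-1$, which means bar degree $\le m+2$. ∎

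In suspended notation, a cyclic pairing on an algebra $A'$ is a functional $\omega'$ of arity two with $\omega't=-\omega'$ and $\omega'b'=0$. We can write $\omega'=\beta(1-t)$. For odd $p$ take $\beta=\omega'/2$. For $p=2$ take the upper triangular part of the alternating form in an ordered basis.

Let $f\colon A\to A'$ be a quasi-isomorphism. The pullback $\omega=\omega'f$ has components
$$\omega_n=\sum_{i+j=n}\beta\,(f_i\otimes f_j)(1-t^i).$$
So $\omega$ kills $\mathbf B^{\rm inv}$, and $\omega b'=0$. By acyclicity, $\omega=gb'$ for a functional $g$ that is unique up to a coboundary. The restriction of $g$ to $\mathbf B^{\rm inv}$ is a cocycle.

The *induced Calabi–Yau structure* is $\tau=g\circ\nu$. It is nondegenerate because $\tau(ab)=\pm\omega_2(sa,sb)$. For a strictly unital cyclic algebra one can take $g(sa)=\pm\langle a,1\rangle$ with no higher components, which recovers the usual trace.

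**Proposition 2.2.** *A Calabi–Yau structure $\tau$ of dimension $d$ is induced by a cyclic model if and only if it kills $J_{-d,\,2-d}$. The model can then be chosen minimal.*

*Proof.* Necessity follows from the construction and Lemma 2.1.

Conversely, suppose that $\tau$ kills $\ker\nu$. Then $\tau=g\circ\nu$ for a homogeneous cocycle $g$ on $\mathbf B^{\rm inv}$. Extend $g$ to $\mathbf B$ and put $\omega=gb'$. Then $\omega b'=0$, $\omega_1=0$, and $\omega_2$ is nondegenerate. Also $\omega$ kills $\mathbf B^{\rm inv}$.

Regard $\omega$ as a noncommutative power series in a homogeneous basis $x_i$ of $(sA)^*$. Since $\omega_n$ annihilates $\ker(1-t)$, it lies in the image of the transpose of $1-t$. Hence it is a sum of graded commutators,
$$\omega_n=\sum_i[x_i,\eta_i].$$
In particular $\omega_2=\sum c_{ij}x_ix_j$ is graded antisymmetric, and alternating if $p=2$.

We now run the Darboux argument of [KS]. In this form it involves no division by integers. Let $n\ge3$. Substitute $x_j+\xi_j$ for $x_j$, where $\xi_j$ has arity $n-1$ and the degree of $x_j$. This leaves $\omega$ unchanged below arity $n$ and changes $\omega_n$ by $\sum c_{ij}[x_i,\xi_j]$. Since $(c_{ij})$ is invertible, we can choose the $\xi_j$ to cancel $\omega_n$.

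Substitutions preserve the closed span of commutators, so we can repeat this for $n=3,4,\dots$. The substitutions converge to an automorphism taking $\omega$ to $\omega_2$. Transporting the differential along it gives an isomorphic minimal $A_\infty$-algebra with $\omega_2b'=0$. This algebra is cyclic and induces $\tau$. ∎

## 3. The obstruction and the cyclotomic Frobenius

We use three known facts. Here $\mathbb T$ is the circle group.

**(F1)** $THH_*(k)=k[\sigma]$ with $|\sigma|=2$. The Frobenius induces an equivalence $THH(k)[\sigma^{-1}]\simeq THH(k)^{tC_p}$. For a $k$-algebra $R$ we have $HH(R)=THH(R)\otimes_{THH(k)}k$, whose underlying spectrum is $THH(R)/\sigma$.

**(F2)** For a $\mathbb T$-equivariant $THH(k)$-module $M$ there are natural equivalences
$$M^{tC_p}\simeq M^{t\mathbb T}/p\simeq(M\otimes_{THH(k)}k)^{t\mathbb T},$$
linear over $THH(k)^{t\mathbb T}$ and compatible with the maps from $M^{t\mathbb T}$.

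For these see [NS, §IV.4] and [BMS, §6]. They define $\varphi\colon THH(A)\to HP(A)$. We normalize $\sigma$ so that $\varphi(\sigma y)=u^{-1}\varphi(y)$. Then
$$\varphi_m(\sigma y)=\varphi_m(y).\tag{1}$$

**(F3)** Let $I=\mathbb Z^2$, with either the product order or the discrete order. For an algebra $R$ in $\mathrm{Fun}(I,\mathrm{Sp})$ there is a natural multiplicative Frobenius
$$\varphi\colon p_!\,THH(R)\to THH(R)^{tC_p}.$$
Here $p_!$ is left Kan extension along multiplication by $p$, and the Tate construction is taken at each index. The map is obtained by realizing Tate diagonals. It is compatible with forgetting the filtration and with passing to the associated graded.

This is [AMMN, Appendix A], where the construction is made for general index categories. The compatibility with the associated graded is written there for one index, and the same argument applies to two.

### A bifiltered Frobenius

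Let $R$ be the unital cobar construction of $\mathbf B$. It is an augmented dg algebra quasi-isomorphic to the unitalization $A^+\simeq k\times A$. Filter it by the total arity and total bar degree of its letters. The cobar part of the differential preserves both numbers, and the part induced by $b'$ lowers both.

Consequently $\operatorname{gr}R$ is quasi-isomorphic to the trivial square-zero extension $k\oplus A$, with $a\in A$ in bidegree $(1,|sa|)$. The filtration is split and the complex is built by adding one arity at a time, so ordinary filtered tensor products compute derived ones.

Let $\mathbf T$ be the fibre of $THH(R)\to THH(k)$. It is a bifiltered spectrum whose colimit is the cyclotomic spectrum $THH(A)$. The universal $A_\infty$-morphism $A^+\to R$ is a filtered quasi-isomorphism. It identifies $\mathbf T\otimes_{THH(k)}k$ with the reduced normalized Hochschild mixed complex of $A^+$. That complex is $\mathbf H$, with the filtration of §2.

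There is a constant $c\geq 0$ such that $F_{n,q}R=0$ unless $n\ge0$ and $q\ge-cn$. This condition is preserved by tensor products and colimits, so it also holds for $\mathbf T$. Each $F_{n,q}\mathbf T$ is therefore a finite extension of graded pieces.

Since $F_{n,q}\mathbf H$ is finite-dimensional, its Tate complex is $F_{n,q}P$. By (F2),
$$(F_{n,q}\mathbf T)^{tC_p}\simeq F_{n,q}P .$$

**Proposition 3.1.** *The Frobenius induces equivalences*
$$\big(F_{\lfloor n/p\rfloor,\lfloor q/p\rfloor}\mathbf T\big)[\sigma^{-1}]\ \simeq\ F_{n,q}P,$$
*compatible with $\varphi\colon THH(A)\to HP(A)$.*

This is a bifiltered version of the noncommutative Cartier isomorphism of Kaledin [Ka], in the form given by Mathew [Ma]. The graded computation follows the pattern of Hesselholt and Madsen; see also [Sp].

*Proof.* The map is given by (F3). By the finiteness just noted, it suffices to check that it is an equivalence on graded pieces.

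Write $\operatorname{gr}R\simeq k\otimes Z$, where $Z$ is the trivial square-zero extension of the sphere spectrum by a finite sum of spheres in arity one. Put $M=THH(k)$, so that $THH(\operatorname{gr}R)=M\otimes THH(Z)$. In bidegree $\mu$ the Frobenius factors as
$$M\otimes THH(Z)_{\mu/p}\to M^{tC_p}\otimes THH(Z)_{\mu/p}\to\big(M\otimes THH(Z)_\mu\big)^{tC_p}.$$
The first two terms are zero if $\mu\notin p\mathbb Z^2$. By (F1) the first arrow inverts $\sigma$. We show that the second is an equivalence.

By edgewise subdivision, $THH(Z)_\mu$ is the realization of
$$[i]\mapsto\big((Z^{\otimes(i+1)})^{\otimes p}\big)_\mu .$$
Its nondegenerate part in simplicial degree $i$ has arity at least $i$, and so vanishes for large $i$. The realization is thus a finite colimit and commutes with $(M\otimes-)^{tC_p}$.

It remains to show that, for a finite bigraded spectrum $U$, the Tate diagonal induces an equivalence
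$$M^{tC_p}\otimes U_{\mu/p}\to\big(M\otimes(U^{\otimes p})_\mu\big)^{tC_p}.$$
Both sides are exact in $U$, because the cross terms in the $p$-th power of an extension are induced from the trivial group, as in [NS, Proposition III.1.1]. For the sphere spectrum placed in one bidegree, the map is the identity of $M^{tC_p}$ or of $0$. So it is an equivalence for all finite $U$. ∎

**Lemma 3.2.** *Let $r=\lfloor q/p\rfloor$, and let $j\in\{r-1,r\}$ have the parity of $m$. Then*
$$J_{m,q}(n)=\varphi_m\Big(\operatorname{im}\big(\pi_jF_{\lfloor n/p\rfloor,r}\mathbf T\to THH_j(A)\big)\Big).$$

*Proof.* Put $Q=F_{\lfloor n/p\rfloor,r}\mathbf T$. Then $Q/\sigma=F_{\lfloor n/p\rfloor,r}\mathbf H$ lies in degrees $\le r$. So $\sigma\colon\pi_{i-2}Q\to\pi_iQ$ is surjective for $i>r$. Since $j+2>r$, the map $\pi_jQ\to\pi_jQ[\sigma^{-1}]$ is surjective. Now apply Proposition 3.1 and periodicity. ∎

Write $\Lambda_m=J_{m,m}$ and $\Lambda_m(n)=J_{m,m}(n)$.

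**Lemma 3.3.**

1. *The map $\pi_{r-1}F_{\infty,r}\mathbf T\to THH_{r-1}(A)$ is surjective.*
2. *The image of $\pi_rF_{\infty,r}\mathbf T$ in $THH_r(A)$ is $\rho^{-1}\Lambda_r$.*
3. *The image of $\pi_rF_{n,r}\mathbf T$ in $THH_r(A)$ lies in $\rho^{-1}\Lambda_r(n)$.*

*Proof.* The spectrum $\operatorname{gr}_{n,q}\mathbf T$ is $THH(k)$ tensored with a finite spectrum, so it is bounded below. Its reduction modulo $\sigma$ is $\operatorname{gr}_{n,q}\mathbf H$, which lies in degrees $q-1$ and $q$. Hence it is $(q-1)$-connective. It follows that $THH(A)/F_{\infty,r}\mathbf T$ is $r$-connective, which proves (1).

Reduction modulo $\sigma$ and passage to homotopy orbits do not change the lowest homotopy group. Therefore $\rho$ induces an isomorphism
$$\pi_r\big(THH(A)/F_{\infty,r}\mathbf T\big)\cong H_r\big(CC/F_{\infty,r}CC\big).$$
So $y\in THH_r(A)$ lifts to $F_{\infty,r}\mathbf T$ exactly when $\rho(y)$ lifts to $F_{\infty,r}CC$. The degree $r$ cycles of $F_{n,r}CC$ have no component in column $0$, so they are exactly the degree $r$ cycles of $F_{n,r}P$. This gives (2) and (3). ∎

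**Proof of Theorem A.** Lemmas 3.2 and 3.3 give
$$J_{m,q}=\Gamma_m^{\lfloor q/p\rfloor}(\Lambda),\qquad J_{m,q}(n)\subset\Gamma_m^{\lfloor q/p\rfloor}\big(\Lambda(\lfloor n/p\rfloor)\big).\tag{2}$$
Take $q=m$. The equality shows by induction that $L^{(n)}\subset\Lambda$. Since $\Lambda(0)=0$ and $\lfloor n/p\rfloor<n$ for $n\ge1$, the inclusion shows by induction that $\Lambda(n)\subset L^{(n)}$. Thus $\Lambda=L$, and part (1) follows from Lemma 2.1.

Now take $m=-d$ and $q=2-d$ in the equality. This gives $J_{-d,\,2-d}=K_d(A)$, and part (2) follows from Proposition 2.2. ∎

## 4. Calabi–Yau varieties

Let $A=R\mathrm{End}(G)$ for a generator $G$ of $\mathrm{Perf}(X)$. By Morita invariance and Zariski descent [BM], the invariants of $A$ are those of $X$.

We use the motivic filtrations of [BMS, Theorems 1.10, 1.12, 1.17 and §8]. They are complete and decreasing, with graded pieces
$$\operatorname{gr}^iTHH=R\Gamma(\tau^{\le i}\Omega^\bullet)[2i],\quad \operatorname{gr}^iHP=R\Gamma(\Omega^\bullet)[2i],\quad \operatorname{gr}^iHC=R\Gamma(\Omega^{\le i})[2i].$$
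Here $\tau^{\le i}$ is the canonical truncation and $\Omega^{\le i}=\Omega^\bullet/\Omega^{>i}$. On graded pieces our maps act as follows.

- $\varphi$ is the inclusion $\tau^{\le i}\Omega^\bullet\to\Omega^\bullet$.
- $HP\to HC$ is the projection $\Omega^\bullet\to\Omega^{\le i}$.
- $u$ lowers the filtration by one and is the identity on $\Omega^\bullet$.
- $\rho$ is the composite $\tau^{\le i}\Omega^\bullet\to\mathcal H^i[-i]\xrightarrow{C}\Omega^i[-i]\to\Omega^{\le i}$, where $C$ is the Cartier isomorphism.

For both $THH$ and $HC$, the spectrum $\mathrm{Fil}^i$ is $(i-d)$-connective. In particular
$$HC_{-d}(A)=H^d(X,\mathcal O)\cong k.$$
By Serre duality, every nonzero functional on this line is a Calabi–Yau structure. The homology of $A$ is symmetric about degree $-d/2$, so any cyclic model has dimension $d$. Theorem A now gives
$$X\text{ is cyclic}\iff K_d(X)=0.\tag{3}$$

For any perfect complex $G'$, the definition of $K_d$ is natural for the inclusion of $R\mathrm{End}(G')$ in $\mathrm{Perf}(X)$. So if $K_d(X)=0$, the restricted Calabi–Yau structure kills $K_d(R\mathrm{End}(G'))$. Hence $R\mathrm{End}(G')$ has a cyclic minimal model, as asserted in §1.

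### Curves

For $d=1$ we have $K_1=\varphi_{-1}(THH_{-1})$. This is the image of Frobenius on $H^1(X,\mathcal O)$, which is zero exactly when $X$ is supersingular. This proves Theorem B(1).

### Height and the Cartier operator

From now on $d\ge2$. Let $Z^1$ be the sheaf of closed one-forms. Put $B_1=d_{\rm dR}\mathcal O$, and let $B_{n+1}\subset Z^1$ be the preimage of $B_n$ under $C\colon Z^1\to\Omega^1$. Define
$$D=\bigcup_{n\ge1}\ker\big(d_{\rm dR}\colon H^d(\mathcal O)\to H^d(B_n)\big).$$

**Lemma 4.1.** *$D=0$ if and only if $X$ has infinite height.*

*Proof.* Serre's isomorphism $W_n\mathcal O/FW_n\mathcal O\cong B_n$ [Se] identifies $d_{\rm dR}\colon\mathcal O\to B_n$ with $V^{n-1}$. Since $H^d$ is right exact, $M_n:=H^d(B_n)$ is the cokernel of $F$ on $H^d(W_n\mathcal O)$. With $M_0=0$, there are exact sequences
$$H^d(\mathcal O)\xrightarrow{d_{\rm dR}}M_n\to M_{n-1}\to0.$$
Thus $D=0$ exactly when every $M_n$ has length $n$. Since $H^d(W_n\mathcal O)$ has length at most $n$, this is the definition of infinite height. ∎

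Consider the complexes, in cohomological degrees $0$ and $1$,
$$\mathcal B_n=[\mathcal O\to B_n]\ \subset\ \mathcal Z=[\mathcal O\to Z^1]\ \subset\ \mathcal D=[\mathcal O\to\Omega^1].$$
Let $\iota,\gamma\colon H^d(\mathcal Z)\to H^d(\mathcal D)$ be induced by the inclusion and by the chain map $(0,C)$, respectively. For a subspace $I\subset H^d(\mathcal D)$ put $\Theta(I)=\iota(\gamma^{-1}I)$.

**Lemma 4.2.** *The image of $\bigcup_n\Theta^n(0)$ in $H^d(\mathcal O)$ is $D$.*

*Proof.* Let $I_n$ be the image of $H^d(\mathcal B_n)$ in $H^d(\mathcal D)$. The map $(0,C)$ induces an isomorphism $\mathcal Z/\mathcal B_{n+1}\cong\mathcal D/\mathcal B_n$. By the long exact sequences, $\gamma^{-1}I_n$ is the image of $H^d(\mathcal B_{n+1})$. So $\Theta(I_n)=I_{n+1}$.

Since $(0,C)$ kills $\mathcal B_1$, we have $I_1\subset\Theta(0)\subset\Theta(I_1)=I_2$. Therefore $\bigcup\Theta^n(0)=\bigcup I_n$. Finally, the sequence $H^d(\mathcal B_n)\to H^d(\mathcal O)\to H^d(B_n)$ is exact. ∎

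Put $e=2-d$. Then
$$\pi_e\operatorname{gr}^1THH=H^d(\mathcal Z),\qquad \pi_e\operatorname{gr}^1HC=H^d(\mathcal D).$$
On these groups $\varphi_e$ induces $\iota$ and $\rho$ induces $\gamma$. Since $\mathrm{Fil}^2$ is $e$-connective, every class in them lifts to $\pi_e\mathrm{Fil}^1$.

### Proof of Theorem B(2)

For $d=2,3$ we have $e=0,-1$ respectively, so $\lfloor e/p\rfloor=e$. Hence
$$L_e^{(n+1)}=\varphi_e\big(\rho^{-1}L_e^{(n)}\big),\qquad K_d=uL_e .$$

For $E=THH$ or $HC$, let $E^i$ be the image of $\pi_e\mathrm{Fil}^iE$ in $\pi_eE$. The group $\pi_{e+1}\operatorname{gr}^0E=H^{d-3}(\mathcal O)$ is zero or consists of the constants, and the constants lift to $E$. It follows that $E^1=\pi_e\mathrm{Fil}^1E$ and $E^1/E^2=\pi_e\operatorname{gr}^1E$.

We need two properties of $\rho$.

(a) It is an isomorphism on $\operatorname{gr}^0$, so $\rho^{-1}(HC^1)=THH^1$.

(b) On $\pi_e\mathrm{Fil}^2$ it is the surjection $H^d(\mathcal H^2)\cong H^d(\Omega^2)\to H^d(\Omega^2/d_{\rm dR}\Omega^1)$. So $\rho(THH^2)=HC^2$.

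Let $I\subset HC^1$ be a subspace, with image $\bar I$ in $H^d(\mathcal D)$. By (a), $\rho^{-1}I$ lies in $THH^1$. Its image in $H^d(\mathcal Z)$ is exactly $\gamma^{-1}\bar I$. Indeed, any lift of a class in $\gamma^{-1}\bar I$ is sent by $\rho$ into $I+HC^2$, and by (b) we can correct the lift so that it is sent into $I$.

By induction, $L_e^{(n)}$ lies in $HC^1$ and has image $\Theta^n(0)$ in $H^d(\mathcal D)$. On $HC^1$ the map $u$ is the projection $HC^1\to H^d(\mathcal D)\to H^d(\mathcal O)$. So $K_d=D$ by Lemma 4.2. Now (3) and Lemma 4.1 finish the proof. ∎

### Proof of Theorem B(3)

For $d\ge4$ we have $r:=\lfloor e/p\rfloor>e$. Let $j\in\{r-1,r\}$ have the parity of $d$, so that $j\ge e$. For $y\in THH_e$ put $y'=\sigma^{(j-e)/2}y$. If $j=r$, then $y'$ is divisible by $\sigma$, so $\rho(y')=0$. In either case (1) gives $\varphi_{-d}(y)=\varphi_{-d}(y')\in K_d$.

Thus $K_d$ contains the image of $H^d(\mathcal Z)\to H^d(\mathcal O)$, and this image contains $D$. Apply (3) and Lemma 4.1. ∎

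## 5. Tensor products

Let $k$ be algebraically closed. Choose an ordinary elliptic curve $E$, and a K3 surface $S$ of Picard number $22$ with Artin invariant $\sigma_0\ge3$. Such surfaces exist in every positive characteristic and have infinite height [Ar, RS, Sh]. Put $X=S\times E$.

We show that $X$ is cyclic and that $X\times X$ is not. This proves Theorem C. Indeed, take for $A$ a cyclic minimal model of $R\mathrm{End}(G)$, where $G$ generates $\mathrm{Perf}(X)$. Then $A\otimes A\simeq R\mathrm{End}(G\boxtimes G)$, and $G\boxtimes G$ generates $\mathrm{Perf}(X\times X)$.

### Step 1: $X$ is cyclic

The group $H^2(X,\mathcal O)$ is pulled back from $S$, so $H^2(X,W_n\mathcal O)\to H^2(X,\mathcal O)$ is surjective. Hence $V\colon H^3(X,W_{n-1}\mathcal O)\to H^3(X,W_n\mathcal O)$ is injective, and $H^3(X,W_n\mathcal O)$ has length $n$.

This module is generated under scalars and $V$ by a product $a\times b$, where $a\in H^2(S,W_n\mathcal O)$ and $b\in H^1(E,W_n\mathcal O)$ lift generators of $H^2(S,\mathcal O)$ and $H^1(E,\mathcal O)$. Since $Fa=0$, we have $F(a\times b)=0$. Since $FV=VF$, Frobenius kills the whole module. So $X$ has infinite height, and Theorem B(2) applies.

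### Step 2: a crystalline class on $S$

Let $H=H^2_{\rm cris}(S/W)$. Let $\psi$ be the crystalline Frobenius divided by $p$, acting on $H[1/p]$. Put $H'=\ker(H\to H^2(S,\mathcal O))$. It has colength one, and $\psi H'\subset H$.

We use two standard facts [I, II.5 and II.7.2]. The fixed vectors of $\psi$ in $H$ are $NS(S)\otimes\mathbb Z_p$, and the lattice $NS(S)\otimes W$ has colength $\sigma_0$ in $H$.

**Lemma 5.1.** *There is $x\in H'$ with $\psi x\in H'$ and $\psi^2x\notin H'$.*

*Proof.* Let $H_n=\{x\in H:\psi^ix\in H\text{ for }0\le i\le n\}$. These lattices decrease and contain $NS(S)\otimes W$.

Suppose that $H_n=H_{n+1}$. Then $\psi$ preserves $H_n$. It is bijective on $NS(S)\otimes W$, so it is bijective on $H_n$ by comparing lengths. Since $k$ is algebraically closed, $H_n$ is spanned by fixed vectors. Hence $H_n=NS(S)\otimes W$.

In particular $H_1\ne H$, so $H_1=H'$. The map $\psi^n$ embeds $H_n/H_{n+1}$ in $H/H_1$. So $H_2$ has colength at most $2<\sigma_0$, and therefore $H_3\ne H_2$. Any $x\in H_2\setminus H_3$ works. ∎

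### Step 3: lifting the classes

We use $TC^-=THH^{h\mathbb T}$ and $TP=THH^{t\mathbb T}$, with the ring maps $\mathrm{can},\varphi\colon TC^-\to TP$. By [BMS] they carry complete multiplicative filtrations with
$$\operatorname{gr}^iTC^-=R\Gamma(\mathcal N^{\ge i}W\Omega^\bullet)[2i],\qquad \operatorname{gr}^iTP=R\Gamma(W\Omega^\bullet)[2i].$$
Here $\mathcal N$ is the Nygaard filtration. For $i\geq0$, the map $\mathrm{can}$ on $\operatorname{gr}^i$ is the inclusion, and $\varphi$ is Frobenius divided by $p^i$. The complex $W\Omega^\bullet/\mathcal N^{\ge i}$ lies in degrees below $i$, and it equals $\mathcal O$ for $i=1$. On a variety of dimension $n$, the spectrum $\mathrm{Fil}^i$ is $(2i-2n)$-connective.

On $S$, the group $\pi_0\mathrm{Fil}^1TC^-$ therefore surjects onto $H^2(\mathcal N^{\ge1}W\Omega^\bullet)=H'$. Choose lifts $x_0$ of $x$ and $x_1$ of $\psi x$. The difference $\varphi(x_0)-\mathrm{can}(x_1)$ comes from $\pi_0\mathrm{Fil}^2TP=H^4(W\Omega^\bullet)$. The map $\mathrm{can}$ is surjective onto this group, because $H^4(W\Omega^\bullet/\mathcal N^{\ge2})=0$. After correcting $x_1$ by a class from $\mathrm{Fil}^2$, we have
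$$\varphi(x_0)=\mathrm{can}(x_1).$$
The class of $\varphi(x_1)$ in $\operatorname{gr}^1$ is $\psi^2x$, whose image in $H^2(S,\mathcal O)$ is nonzero.

On $E$, both $\pi_{-1}\mathrm{Fil}^0TC^-$ and $\pi_{-1}\mathrm{Fil}^0TP$ equal $H^1_{\rm cris}(E/W)$. Since $E$ is ordinary, there is a class $\epsilon$ with $\varphi(\epsilon)=\mathrm{can}(\epsilon)$ and with nonzero image in $H^1(E,\mathcal O)$.

### Step 4: $X\times X$ is not cyclic

For $i=0,1$ put
$$z_i=x_i\times\epsilon\times x_i\times\epsilon\in\pi_{-2}\mathrm{Fil}^2TC^-(X\times X).$$
Let $y_i$ be its image in $THH_{-2}(X\times X)$. By multiplicativity, $\varphi(z_0)=\mathrm{can}(z_1)$. Mapping this equality along $TP\to HP\to HC$ gives
$$\varphi_{-2}(y_0)=\rho(y_1).$$
Since $\lfloor-2/p\rfloor=-1$, we have $L_{-2}=\varphi_{-2}(THH_{-2})$. Thus $\rho(y_1)\in L_{-2}$.

By definition,
$$K_6=\begin{cases}\varphi_{-6}(THH_{-2})&p\ge5,\\ \varphi_{-6}(\rho^{-1}L_{-2})&p=2,3.\end{cases}$$
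In both cases $\varphi_{-6}(y_1)\in K_6$. This element is the image of the $\operatorname{gr}^2$-class of $\varphi(z_1)$ under $H^6_{\rm cris}\to H^6(X\times X,\mathcal O)$. It is the Künneth product of the images of $\psi^2x,\epsilon,\psi^2x,\epsilon$, so it is nonzero. By (3), $X\times X$ is not cyclic. This proves Theorem C. ∎

**Remark 5.2.** Tradler and Umble also phrase their conjecture through Cho's three conditions on a homotopy inner product: skew symmetry, closedness and homological nondegeneracy. For odd $p$, the same example refutes this version.

In suspended notation, a homotopy inner product assigns a scalar $c(i,j)$ to a cyclic word $a_1\cdots a_n$ with two distinct marked positions. The first two conditions read
$$c(i,j)=-c(j,i),\qquad c(i,j)+c(j,l)+c(l,i)=0.$$
Put $\omega(a_1,\dots,a_n)=c(1,n)$ for $n\geq 2$, and $\omega_1=0$. The defining equation of a homotopy inner product gives $\omega b'=0$, and the two conditions give $\omega N=0$. Both identities persist after pulling back to a minimal model.

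For $d=6$ the functional $\omega$ is supported in bar degree $-4$, which is prime to $p$. No basis word of this degree is a $p$-th power, so every invariant tensor of this degree is a norm. Thus $\omega$ kills $\mathbf B^{\rm inv}$, and the proof of Proposition 2.2 would produce a cyclic model of $A\otimes A$.

## 6. Closed surfaces

**Proof of Theorem D.** Let $A=C^*(\Sigma;k)$ and $H=H^*(\Sigma;k)$. Any cyclic model has dimension $2$. We show that $\dim HC_{-2}(A)\le1$ and $K_2(A)\ne0$. Then no nonzero functional kills $K_2(A)$, and Theorem A applies.

The algebra $H$ is the quadratic dual of
$$\Pi=k\langle x_1,y_1,\dots,x_g,y_g\rangle\Big/\Big(\sum_i[x_i,y_i]\Big).$$
The leading word $x_1y_1$ of the relation has no self-overlap. Hence $\Pi$ is Koszul, and the words avoiding $x_1y_1$ form a basis.

Multiplying such a word on either side by $x_2$ or $y_2$ gives another basis word. So the normal form of a central element commutes with $x_2$ and $y_2$ already in the free algebra. It lies in $k[x_2]\cap k[y_2]=k$. Thus the centre of $\Pi$ is $k$.

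The Koszul complex $H\otimes\Pi^*$, where $\Pi^*$ is the graded dual, computes $HH(H)$. Its term $H^i\otimes\Pi^*$ lies in degree $-i$. The dual of its last differential is $z\mapsto([z,x_i],[z,y_i])_i$. So $HH_j(H)=0$ for $j<-2$, and $HH_{-2}(H)=k$.

Filter the Hochschild complex of a minimal model of $A$ by the sum of the cohomological degrees of the entries. This filtration is exhaustive and bounded below, and each $m_n$ with $n\ge3$ lowers it. Therefore $HH_j(A)$ is a subquotient of $HH_j(H)$. It follows that $HC_{-2}(A)=HH_{-2}(A)$ has dimension at most one.

Since $\rho$ kills multiples of $\sigma$, equation (1) gives $K_2(A)\supset\varphi_{-2}(THH_{-2}(A))$. Consider the composite of spectra
$$A\to THH(A)\xrightarrow{\varphi}HP(A)\to HC(A).$$
It is natural in the algebra, and for the algebra $k$ it induces the Frobenius of $k$ on $\pi_0$. Since $A=k^\Sigma$, evaluation at the points of $\Sigma$ gives a map $HC(A)\to HC(k)^\Sigma$. By naturality, the composite
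$$H^2(\Sigma;k)\to THH_{-2}(A)\xrightarrow{\varphi_{-2}}HC_{-2}(A)\to\pi_{-2}\big(HC(k)^\Sigma\big)=H^2(\Sigma;k)$$
is Frobenius on coefficients. It is nonzero, so $K_2(A)\ne0$. ∎
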